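# A stable converse to Myers' theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a closed connected manifold $M$ has finite fundamental group if and only if $M\times S^q$ admits a metric of positive Ricci curvature for all large $q$. If $M^n$ is simply connected, every $q\ge 2n-1$ works. We also prove that every closed simply connected manifold of dimension at least five admits positive Bakry–Émery Ricci curvature. Hence it is the orbit space of a free isometric action on a closed manifold of positive Ricci curvature. The main tool is a surgery theorem for weighted Ricci curvature with no geometric hypothesis on the handles.

## 1. Introduction

Galaz-García, Kell, Mondino and Sosa [GKMS], extending work of Lott [Lo], showed that lower Ricci bounds pass to quotients by compact groups of isometries, in a weighted sense. This raises a topological question: which manifolds are quotients of closed manifolds with $\mathrm{Ric}>0$, or factors of them? By Myers' theorem their fundamental groups are finite. We show that this is the only restriction on factors, and in high dimensions the only restriction on quotients. All manifolds are smooth.

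**Theorem A.** *Let $M^n$, $n\ge3$, be a closed connected manifold with finite fundamental group. Then $M\times S^q$, and more generally every linear $S^q$-bundle over $M$, admits a metric with $\mathrm{Ric}>0$ provided that*

1. *$q\ge 2n-1$, if $M$ is simply connected;*
2. *$q\ge d(n+d)-1$, if $\pi_1M$ embeds in $SU(d)$, $d\ge2$.*

Every finite group embeds in some $SU(d)$, and the case $n\le2$ is classical. So **$\pi_1M$ is finite if and only if $M\times S^q$ admits $\mathrm{Ric}>0$ for all large $q$.**

The bound on $q$ depends only on $n$ and $\pi_1M$. The dependence on $\pi_1M$ cannot be removed. Indeed, every finite group is the fundamental group of a closed 4-manifold, while under $\mathrm{Ric}\ge 0$ the number of generators of the fundamental group of a closed manifold is bounded in terms of the dimension [KW].

For a metric $g$, a function $f$ and $q\in(0,\infty]$, put
$$\mathrm{Ric}^q_f=\mathrm{Ric}+\nabla^2f-\tfrac1q\,df\otimes df,\qquad \mathrm{Ric}_f=\mathrm{Ric}_f^\infty .$$

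**Theorem B.** *A closed connected manifold $M^n$ admits a pair $(g,f)$ with $\mathrm{Ric}_f>0$ in each of the following cases:*

1. *$M$ is simply connected and $n\ge5$;*
2. *$\pi_1M$ is isomorphic to a finite subgroup of $SU(d)$, $d\ge3$, and $n\ge d^2+1$.*

*Each such $M$ is the orbit space of a free isometric action of a compact connected Lie group on a closed manifold with $\mathrm{Ric}>0$. In particular, it carries an $\mathsf{RCD}^*(K,N)$ structure with $K>0$ and $N<\infty$.*

This includes spin manifolds with nonzero $\hat A$-genus, which have no metric of positive scalar curvature.

Both theorems come from the following result. Call a compact manifold, possibly with boundary, **$q$-positive** if it admits $(g,f)$ with $\mathrm{Ric}_f^q>0$ and strictly convex boundary. No boundary condition is imposed on $f$. We write $D(\xi)$ and $S(\xi)$ for the disc and sphere bundles of a vector bundle $\xi$, and corners are always rounded.

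**Theorem C.** *Let $V$ be obtained from a compact manifold $W$ by attaching handles of index at least $3$.*

1. *If $V$ is $q$-positive, where $1<q\le\infty$, then $W$ is $q$-positive with the same $q$.*
2. *If $V$ is closed and admits $\mathrm{Ric}>0$, then $\partial D(\xi)$ admits $\mathrm{Ric}>0$ for every vector bundle $\xi\to W$ of rank at least $3$.*
3. *If $W$ is $\infty$-positive, then so is $V$.*

The index bound in (2) is sharp, by Myers' theorem applied to $W=S^1\times D^{n-1}\subset S^n$. Theorem C also gives Ricci-positive manifolds with arbitrary simply connected homotopy type up to the middle dimension.

**Corollary D.** *Let $k\ge3$.*

1. *Every finite simply connected simplicial complex of dimension $k$ is a retract of a closed $(2k+3)$-manifold with $\mathrm{Ric}>0$, by a $(k+3)$-connected retraction.*
2. *If $X$ is a compact simply connected manifold built from handles of index at most $k$, and $\dim X\ge3k+1$, then $\partial X$ admits $\mathrm{Ric}>0$.*

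### Previous results

For positive scalar curvature, the surgery theorem of Gromov–Lawson [GL] and Schoen–Yau leads to a classification of simply connected manifolds of dimension at least five [St]. The surgery theorems for $\mathrm{Ric}>0$ of Sha–Yang [SY], Wraith [Wr] and Reiser [Re] require a special metric on a large neighbourhood of the surgery sphere. They apply to particular families, such as connected sums and plumbings. Sphere bundles with fibre dimension at least two admit $\mathrm{Ric}>0$ if the base does [Na].

To my knowledge, the strongest earlier results towards Theorems A and B are the following.

- Reiser and Tripaldi [RT] proved that $\mathrm{Ric}_f>0$ survives connected sums with weighted core manifolds, and certain surgeries on round totally geodesic spheres. They obtained $\mathrm{Ric}_f>0$ on all simply connected spin 5-manifolds, and on some non-spin 5-manifolds and highly connected manifolds.
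- Li [Li] obtained $\mathrm{Ric}_f>0$ on all homotopy spheres of dimension at least seven, answering a question of Wei and Wylie [WW].

For those manifolds, Lott's warped product [Lo] gives $\mathrm{Ric}>0$ on $M\times S^q$ for an unspecified $q$ depending on $M$. What is new here is that $M$ is arbitrary, that $q$ is explicit and uniform, and that the hypotheses on the handles are purely topological. We do not determine the least possible $q$, and Theorem B leaves dimension four open.

### Method

Theorem A is proved by removing handles. We embed $M$ in a Ricci-positive manifold and drill out the cocores of the complementary handles until only a tubular neighbourhood of $M$ remains. The key point is that drilling preserves both the convexity of the boundary and the parameter $q$, so it can be repeated any number of times.

Drilling out points and then closing up recovers the Sha–Yang manifolds [SY]. Our neck is a conformal change of a Gromov–Lawson neck. The use of a weight to change a cone angle locally appears in [HNW, RT], and its use to compensate for expanding flat directions appears in [PW]. For a handle of top index, Section 6 is close to Li's construction [Li].

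## 2. Conventions and quoted results

The second fundamental form is $\mathrm{II}=\langle\nabla\nu,\cdot\rangle$, where $\nu$ is the outward unit normal. *Strictly convex* means $\mathrm{II}>0$, and *weakly convex* means $\mathrm{II}\ge0$. We write $d\psi^2=d\psi\otimes d\psi$. For $\tilde g=e^{2\varphi}g$ in dimension $n$,
$$
\begin{aligned}
\mathrm{Ric}_{\tilde g}&=\mathrm{Ric}_g-(n-2)(\nabla^2\varphi-d\varphi^2)-\big(\Delta\varphi+(n-2)|d\varphi|^2\big)g,\\
\tilde\nabla^2\psi&=\nabla^2\psi-d\varphi\otimes d\psi-d\psi\otimes d\varphi+\langle d\varphi,d\psi\rangle g,\\
\widetilde{\mathrm{II}}&=e^{\varphi}\big(\mathrm{II}+\nu(\varphi)g\big).
\end{aligned}\tag{2.1}
$$
For finite $q$ and $u=e^{-f/q}$ we have $\mathrm{Ric}_f^q=\mathrm{Ric}-q\nabla^2u/u$. On a compact manifold, $\mathrm{Ric}_f>0$ implies $\mathrm{Ric}_f^q>0$ for all large $q$.

Besides standard differential topology, we use three results.

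**Gluing** (Perelman [Pe]; see [BWW] for details). Suppose two compact manifolds with $\mathrm{Ric}>0$ are glued by an isometry of their boundaries, and $\mathrm{II}_1+\mathrm{II}_2>0$. Then the union admits $\mathrm{Ric}>0$.

**Geometric connectivity** (Wall [W2]). If $Y$ is a compact connected manifold of dimension at least $6$ and $(Y,\partial Y)$ is 2-connected, then $Y$ is obtained from a collar of $\partial Y$ by attaching handles of index at least $3$.

**Stable thickenings** (Wall [W1]). Let $K$ be a finite connected $k$-complex and $n\ge\max(2k+1,6)$. Let $K\to X_i$, $i=1,2$, be simple homotopy equivalences to compact $n$-manifolds for which $\pi_1\partial X_i\to\pi_1X_i$ is an isomorphism. If the tangent bundles pull back to stably isomorphic bundles on $K$, then $X_1$ and $X_2$ are diffeomorphic.

The last result is used only for Theorem B(2) and Corollary D(2).

## 3. Drilling

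A submanifold $Z\subset W$ is *neat* if it is transverse to $\partial W$ and $\partial Z=Z\cap\partial W$.

**Proposition 3.1.** *Let $1<q<\infty$, let $W^n$ be $q$-positive, and let $Z\subset W$ be a compact neat submanifold of codimension at least $3$. Then the complement of an open tubular neighbourhood of $Z$ is $q$-positive.*

*Proof.* Let $(g,f)$ be the given structure. Write the codimension as $m+1$, so that $m\ge2$, and put $l=\dim Z=n-m-1$.

In Step 4 we choose a function $r$ comparable to the distance from $Z$. Put $t=-\log r$, and let a dot denote $d/dt$. We consider
$$\tilde g=e^{2\varphi}\big(g+(L^2-1)\,dr^2\big),\qquad \tilde f=f+q\omega,\tag{3.1}$$
where $\varphi,\omega$ and $L\ge1$ are functions of $t$. Write $\widetilde{\mathcal R}$ for the tensor $\mathrm{Ric}^q_{\tilde f}$ of $\tilde g$, and set
$$\alpha=\dot\varphi,\qquad\beta=\dot\omega .$$
Adding constants to $\varphi$ and $\omega$ does not change $\widetilde{\mathcal R}$. Fix
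$$c=1+\frac{n-2}{q},\qquad \alpha_0=\frac1{16c(n-2)},\qquad\beta_0=\frac{(n-2)\alpha_0}{q}.$$

**Step 1. The flat model.** Suppose first that $g=dr^2+r^2g_{S^m}+|dz|^2$ on $\mathbb R^{m+1}\times\mathbb R^l$ and $f=0$. Then
$$\tilde g=(La)^2dt^2+a^2g_{S^m}+b^2|dz|^2,\qquad a=e^{\varphi-t},\quad b=e^{\varphi},\quad u=e^{-\tilde f/q}=e^{-\omega}.$$
Define
$$\kappa=1-\alpha-\dot L/L,\qquad Q=m(1-\alpha)-l\alpha+q\beta,\qquad P=m(1-\alpha)^2+l\alpha^2+q\beta^2 .$$
Then $\widetilde{\mathcal R}$ is diagonal. Its eigenvalues in the $t$, $z$ and sphere directions are $(La)^{-2}$ times
$$
\begin{aligned}
E_t&=\dot Q+\kappa Q-P,\\
E_z&=\alpha(Q-\kappa)-\dot\alpha,\\
E_S&=(m-1)L^2-(1-\alpha)(Q-\kappa)-\dot\alpha .
\end{aligned}\tag{3.2}
$$

To check this, let a prime denote $(La)^{-1}d/dt$. Put $(y_1,y_2,y_3)=(a'/a,\,b'/b,\,u'/u)$ and $(n_1,n_2,n_3)=(m,l,q)$. The warped product formulas give the eigenvalues
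$$-\sum n_i(y_i'+y_i^2),\qquad -y_2'-y_2\sum n_iy_i,\qquad \frac{m-1}{a^2}-y_1'-y_1\sum n_iy_i .$$
Here $y_i=x_i/(La)$ with $(x_1,x_2,x_3)=(\alpha-1,\alpha,-\beta)$, and $y_i'=(\dot x_i+\kappa x_i)/(La)^2$. Since $\sum n_ix_i=-Q$ and $\sum n_ix_i^2=P$, we obtain (3.2).

The principal curvatures of the boundary of $\{t\le T\}$ are $(\alpha-1)/(La)$ and $\alpha/(La)$. This boundary is therefore strictly convex if $\alpha(T)>1$.

**Step 2. A profile.** *We construct smooth functions $\alpha,\beta$ and $L\ge1$ on an interval $[0,T]$ such that $(\alpha,\beta,L)=(\alpha_0,\beta_0,1)$ near $0$, $\alpha(T)=2$, and all three expressions (3.2) are positive.*

We prescribe $\alpha,\beta,\kappa$ and recover $L$ from $\dot L/L=1-\alpha-\kappa$ and $L(0)=1$. For the constant triple $(\alpha_0,\beta_0,\kappa_0)$ with $\kappa_0=1-\alpha_0$, we have $L=1$, $Q=m-\alpha_0$, and
$$E_z=E_S=(m-1)\alpha_0,\qquad E_t=(m-1)\alpha_0-c(n-2)\alpha_0^2>0 .$$
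In particular, $0<P/Q<\kappa_0<Q$ at $(\alpha_0,\beta_0)$. Choose $\kappa_1\in(P/Q,\kappa_0)$ with $\kappa_0-\kappa_1<\alpha_0$.

We construct the last part of the profile first. The set
$$\mathcal C=\{(\alpha,\beta):\ \alpha>0,\ Q>\sqrt P\,\}$$
is convex, because $Q$ is affine and $\sqrt P$ is convex. It contains $(\alpha_0,\beta_0)$. It also contains $(2,\beta_1)$ for large $\beta_1$, because $q>\sqrt q$. Along the segment joining these two points, choose a smooth $\kappa$ that starts at $\kappa_1$ and satisfies $P/Q<\kappa<Q$.

On this compact path, $\kappa Q-P$ and $\alpha(Q-\kappa)$ have positive lower bounds. Traverse the path so slowly that $E_t,E_z>0$, with a parametrisation that is stationary near both ends. Fix this parametrisation. It determines $L$ up to a constant factor, and $E_t,E_z$ do not depend on that factor. Since $m\ge2$, there is a number $L_*$ with the following property: if $L\ge L_*$ at the start of this part, then $L\ge1$ and $E_S>0$ throughout it.

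For the first part, keep $(\alpha,\beta)=(\alpha_0,\beta_0)$. Starting from $\kappa=\kappa_0$ near $t=0$, decrease $\kappa$ to $\kappa_1$ and then hold it constant. We have $E_t,E_z>0$ and $\dot L/L=\kappa_0-\kappa\ge0$. Moreover,
$$E_S\ge (m-1)\alpha_0-(1-\alpha_0)(\kappa_0-\kappa_1)>0 .$$
While $\kappa=\kappa_1$, the function $L$ grows exponentially. Wait until $L\ge L_*$ and append the last part. This completes the profile, which is now fixed.

**Step 3. Stability.** Return to general $(g,f,r)$. By the *data* at a point, in a $g$-orthonormal coframe $e^0,\dots,e^{n-1}$, we mean the components of
$$dr,\qquad r\nabla^2r,\qquad r^2\mathrm{Rm},\qquad r\,df,\qquad r^2\nabla^2f .$$
The flat model has the data $\big(e^0,\ \sum_{i=1}^m e^i\otimes e^i,\ 0,\ 0,\ 0\big)$.

Put $h=L^2-1$ and $\bar g=g+h\,dr^2$. With $h_r=dh/dr=-\dot h/r$, we have
$$
\begin{aligned}
\bar\nabla^2\psi&=\nabla^2\psi-\frac{\langle dr,d\psi\rangle}{1+h|dr|^2}\Big(h\nabla^2r+\tfrac12h_r\,dr^2\Big),\\
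\overline{\mathrm{Rm}}&=\mathrm{Rm}+\frac{(h\nabla^2r+h_r\,dr^2)\odot\nabla^2r}{2(1+h|dr|^2)} .
\end{aligned}\tag{3.3}
$$
Here $\odot$ is the Kulkarni–Nomizu product, normalised so that the unit sphere has $\mathrm{Rm}=\frac12g\odot g$. Where $h>0$, these are the Gauss formulas for the graph of $\int\sqrt h\,dr$ in $W\times\mathbb R$. They are trivial in the interior of $\{h=0\}$, so by continuity they hold everywhere.

By (3.3) and (2.1), the components of $r^2\widetilde{\mathcal R}$ and of $r\tilde\nabla^2r$ are fixed continuous functions of the data and of $(\alpha,\dot\alpha,\beta,\dot\beta,L,\dot L)$. The profile has compact domain. Hence there is $\delta>0$ with the following property.

> $(*)$ Let $t_1$ be arbitrary, and use the translated profile on $t_1\le t\le t_1+T$. Suppose that at every point of this region the data, in some orthonormal coframe, are within $\delta$ of the model data. Then $\widetilde{\mathcal R}>0$ there, and the face $\{t=t_1+T\}$ is strictly convex.

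Decrease $\delta$ so that this closeness also implies
$$|dr|^2\le2,\qquad r\Delta r-|dr|^2\ge\tfrac34 .\tag{3.4}$$
This is possible because the model values are $1$ and $m-1\ge1$.

**Step 4. The function $r$.** In a normal collar of $\partial W$, write $g=d\sigma^2+g_\sigma$. After an isotopy we may assume that $Z$ is a product in a smaller collar. Using a cutoff supported close to $\partial W$, choose a metric $\hat g$ that equals $d\sigma^2+g_0$ near $\partial W$ and is as $C^0$-close to $g$ as we wish. If $\partial W$ is empty, take $\hat g=g$.

Let $r$ be the $\hat g$-distance from $Z$. On a small punctured tubular neighbourhood of $Z$, the function $r$ is smooth and
$$\langle dr,d\sigma\rangle_g=0\quad\text{along }\partial W.\tag{3.5}$$
In suitable $\hat g$-orthonormal coframes, $dr=\hat e^0$ and $r\hat\nabla^2r=\sum_{i=1}^m\hat e^i\otimes\hat e^i+O(r)$. For fixed $\hat g$ we also have $r\nabla^2r-r\hat\nabla^2r=O(r)$, and the last three data tend to zero with $r$.

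We may therefore first fix $\hat g$ close enough to $g$, and then $t_0$ large enough, so that the data are within $\delta$ of the model on all of $\{t\ge t_0\}$. We also require $16(1+2c)\,r|df|\le1$ there.

**Step 5. Joining the profile to the given metric.** When $L=1$ and $q\omega=(n-2)\varphi$, formula (2.1) gives
$$\widetilde{\mathcal R}=\mathrm{Ric}_f^q-\big(\Delta\varphi-\langle df,d\varphi\rangle\big)g-c\big(d\varphi\otimes df+df\otimes d\varphi+(n-2)\,d\varphi^2\big).$$
Here
$$d\varphi=-\frac{\alpha}{r}\,dr,\qquad -r^2\Delta\varphi=\alpha\big(r\Delta r-|dr|^2\big)-\dot\alpha|dr|^2 .$$
Suppose that $0\le\alpha\le\alpha_0$ and $\dot\alpha\ge0$. By (3.4) and our choices, each of $c(n-2)|d\varphi|^2$ and $(1+2c)|df||d\varphi|$ is at most $\alpha/(8r^2)$. Thus, on $\{t\ge t_0\}$,
$$\widetilde{\mathcal R}\ge\mathrm{Ric}_f^q+r^{-2}\big(\tfrac12\alpha-2\dot\alpha\big)g.\tag{3.6}$$

Take $\varphi=0$ for $t\le t_0$. On $[t_0,t_0+1]$, let $\alpha$ rise from zero to a small positive constant. If it is small enough in $C^1$, the right side of (3.6) is positive, because $\mathrm{Ric}_f^q>0$. Then let $\alpha$ increase, with $\dot\alpha\le\alpha/4$, until it equals $\alpha_0$ near some time $t_1$. Again $\widetilde{\mathcal R}>0$ by (3.6).

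Near $t_1$ we have $(\alpha,\beta,L)=(\alpha_0,\beta_0,1)$, so we can continue with the translated profile. By $(*)$ we obtain $\widetilde{\mathcal R}>0$ on
$$W'=W\setminus\{r<r_1\},\qquad r_1=e^{-t_1-T},$$
and the new face $\{r=r_1\}$ is strictly convex.

**Step 6. The old boundary and the corner.** By (3.5) and (3.3), along $\partial W$ we have $|d\sigma|_{\bar g}=1$ and $\bar\nabla^2\sigma=\nabla^2\sigma$. The unit normal is the same for $g$ and $\bar g$, and $\nu(\varphi)=0$. Therefore $\widetilde{\mathrm{II}}=e^\varphi\,\mathrm{II}>0$ on the old face.

The two faces meet transversally. Near their intersection, write $W'=\{\rho_1\le0,\ \rho_2\le0\}$ with defining functions $\rho_i$. Both faces are strictly convex, so after replacing $\rho_i$ by $e^{C\rho_i}-1$ with $C$ large, both Hessians are positive definite near the corner. Let $\zeta$ be a smooth convex function with $\zeta(s)=|s|$ outside a small interval about $0$, and put
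$$\rho=\tfrac12\big(\rho_1+\rho_2+\zeta(\rho_1-\rho_2)\big).$$
Then $d\rho$ is a convex combination of $d\rho_1$ and $d\rho_2$, so it is nonzero. The Hessian of $\rho$ is at least the same convex combination of the two Hessians. Hence $\{\rho\le0\}$ rounds the corner and has strictly convex boundary. ∎

**Proof of Theorem C(1).** By compactness we may assume $q<\infty$. The cocore of a $k$-handle is a neat disc of codimension $k$, and removing a tubular neighbourhood of it undoes the handle attachment. Apply Proposition 3.1 to the handles in reverse order. ∎

## 4. From weighted to ordinary Ricci curvature

We first recall the curvature of a bundle with small fibres. Let $B$ and $F^p$ be compact Riemannian manifolds. Consider an $F$-bundle over $B$ with a compact structure group acting isometrically on $F$, and choose a connection. For a function $v>0$ on $B$, form the metric
$$G=g_B+\varepsilon^2v^2g_F ,$$
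with horizontal and vertical spaces orthogonal. Denote its vertical part by $G^{\mathcal V}$. As $\varepsilon\to0$, with errors measured in $G$,
$$\mathrm{Ric}_G=\Big(\mathrm{Ric}_B-p\frac{\nabla^2v}{v}\Big)\oplus\Big(\mathrm{Ric}_F-\Big(\frac{\Delta v}{v}+(p-1)\frac{|dv|^2}{v^2}\Big)G^{\mathcal V}\Big)+O(\varepsilon).\tag{4.1}$$

For a flat connection this is the warped product formula, with no error. In general, the metric $v^{-2}G=v^{-2}g_B+\varepsilon^2g_F$ has totally geodesic fibres and O'Neill tensor of size $O(\varepsilon)$. Its Ricci tensor [Be, 9.70] and the Hessian of $\log v$ therefore agree with those of the product metric up to $O(\varepsilon)$. Now (4.1) follows from (2.1).

**Proposition 4.1.** *Let $q\ge2$ be an integer, let $W$ be $q$-positive, and let $\xi\to W$ be a vector bundle of rank $q+1$. Then $\partial D(\xi)$ admits $\mathrm{Ric}>0$.*

*Proof.* Put $\Sigma=\partial W$ and $u=e^{-f/q}$. Choose a metric connection on $\xi$ that is pulled back from $\Sigma$ on a normal collar. We treat separately the two pieces of
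$$\partial D(\xi)=S(\xi)\cup D(\xi|_\Sigma).$$

On $S(\xi)$ use $G_1=g+\varepsilon^2u^2g_{S^q}$. In (4.1), the horizontal term is $\mathrm{Ric}_f^q>0$. The vertical eigenvalues are $(q-1)/(\varepsilon u)^2+O(1)$. So $\mathrm{Ric}_{G_1}>0$ for small $\varepsilon$. The boundary has
$$\mathrm{II}_1=\mathrm{II}_\Sigma\oplus\frac{\nu(u)}{u}\,G_1^{\mathcal V}.$$

Regard the fibre of $D(\xi|_\Sigma)$ as the cap $F=\{\theta\le\pi/4\}\subset S^{q+1}$, where $\theta$ is the distance from a pole. Put $v=\sqrt2\,u|_\Sigma$. For a constant $\mu>0$ define
$$G=g_\Sigma+\varepsilon^2v^2g_F,\qquad \varphi=\varepsilon\mu\big(\cos\theta-\cos\tfrac\pi4\big),\qquad G_2=e^{2\varphi}G .$$
The function $\varphi$ is well defined because $\theta$ is $O(q+1)$-invariant. It vanishes on the boundary, so $G_1$ and $G_2$ induce the same metric on $S(\xi|_\Sigma)$.

The gradient of $\varphi$ is vertical and has norm $O(1)$. Its Hessian has the following blocks.

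- The horizontal block vanishes, since $\varphi$ is constant along horizontal geodesics.
- The vertical block is the Hessian within the fibre.
- The fibres are umbilic, so $\nabla^2\varphi(X,U)=-(Xv/v)\,d\varphi(U)$ for horizontal $X$ and vertical $U$.

Hence
$$\nabla^2\varphi=-\frac{\mu\cos\theta}{\varepsilon v^2}\,G^{\mathcal V}+O(1).$$
By (4.1), $\mathrm{Ric}_G$ is bounded below independently of $\varepsilon$. So (2.1) gives
$$\mathrm{Ric}_{G_2}\ge\Big(\frac{(q+1)\mu\cos\theta}{\varepsilon v^2}-C\Big)G,$$
where $C$ does not depend on $\varepsilon$. For each fixed $\mu$, this is positive when $\varepsilon$ is small.

The outward unit normal of this piece is $(\varepsilon v)^{-1}\partial_\theta$, and on the boundary
$$\mathrm{II}_2=\frac1{\varepsilon v}\,G^{\mathcal V}-\frac{\mu}{2u}\,G .$$
Fix $\mu$ so that $\mathrm{II}_\Sigma>\frac{\mu}{2u}g_\Sigma$. For small $\varepsilon$ we then have $\mathrm{II}_1+\mathrm{II}_2>0$, and Perelman's gluing theorem applies. ∎

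**Proof of Theorem C(2).** Let $\xi$ have rank $q+1\ge3$. Taking $f=0$ shows that $V$ is $q$-positive. By Theorem C(1), so is $W$. Apply Proposition 4.1. ∎

## 5. Proof of Theorem A and Corollary D

Recall that a map of connected spaces is 2-connected if it is bijective on $\pi_1$ and surjective on $\pi_2$.

**Lemma 5.1.** *Let $V$ be a closed connected manifold of dimension at least $6$. Let $K\subset V$ be a closed connected submanifold, or a connected subcomplex of a smooth triangulation, of codimension at least $3$. Suppose the inclusion is 2-connected. Then $V$ is obtained from a smooth regular neighbourhood $W$ of $K$ by attaching handles of index at least $3$.*

*Proof.* Let $Y=V\setminus\operatorname{int}W$. We have $\partial W\simeq W\setminus K$ and $Y\simeq V\setminus K$. By general position, these spaces are connected, and the inclusions identify the fundamental groups of $\partial W$, $W$, $Y$ and $V$. Excision in the universal cover gives
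$$H_i(\tilde Y,\partial\tilde Y)=H_i(\tilde V,\tilde W)=0\qquad(i\le2).$$
By the Hurewicz theorem, $(Y,\partial Y)$ is 2-connected. Apply geometric connectivity. ∎

**Proof of Theorem A.** We first find a 2-connected embedding of $M$, of codimension at least $3$, in a closed manifold $V^N$ with $\mathrm{Ric}>0$ and $6\le N\le q+1$.

In case (1), take $V=S^{2n}$ and use Whitney's embedding theorem.

In case (2), let $\Gamma=\pi_1M\subset SU(d)$ and $j=\lfloor n/2\rfloor$. The Stiefel manifold $\tilde V=SU(d+j)/SU(j)$ of unitary $d$-frames in $\mathbb C^{d+j}$ is $2j$-connected, and $2j\ge n-1\ge2$. Its normal homogeneous metric has $\mathrm{Ric}>0$ [Na]. The group $SU(d)$ acts on it freely and isometrically by changing the frame. Put $V=\tilde V/\Gamma$. Its dimension $N=d^2+2dj$ satisfies
$$2n+2\le N\le d(n+d).$$
The bundle $\tilde M\times_\Gamma\tilde V\to M$ has $(n-1)$-connected fibre, so it has a section. This gives a map $M\to V$ that is an isomorphism on $\pi_1$. The map is 2-connected because $\pi_2V=0$, and it is homotopic to an embedding because $N>2n$.

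In both cases let $\nu_M$ be the normal bundle of $M$ in $V$, and let $\eta\to M$ be any vector bundle of rank $q+1$. The space of linear injections $\mathbb R^{N-n}\to\mathbb R^{q+1}$ is $(q-N+n)$-connected, and $q-N+n\ge n-1$. Hence $\nu_M$ embeds in $\eta$, and
$$\eta\cong\nu_M\oplus\eta',\qquad\operatorname{rank}\eta'\ge n\ge3 .$$
Let $W=D(\nu_M)\subset V$, and let $\xi$ be the pullback of $\eta'$ to $W$. By Lemma 5.1 and Theorem C(2), the manifold
$$\partial D(\xi)=\partial\big(D(\nu_M)\times_MD(\eta')\big)\cong S(\eta)$$
admits $\mathrm{Ric}>0$. ∎

**Proof of Corollary D(1).** Embed the complex $K$ in $S^{2k+1}$, with smooth regular neighbourhood $W$. By Lemma 5.1 and Theorem C(2), $E=\partial(W\times D^3)$ admits $\mathrm{Ric}>0$. It contains $K\times\{\mathrm{pt}\}\subset W\times S^2$, and the composite $E\to W\times D^3\to K$ is a retraction onto this copy of $K$. The spine $K$ has codimension $k+4$ in $W\times D^3$, so the retraction is $(k+3)$-connected by general position. ∎

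Corollary D(2) is the case $V=S^{2k+1}$ of the next statement.

**Proposition 5.2.** *Let $X$ be a compact connected manifold built from handles of index at most $k$. Suppose there is a 2-connected map from $X$ to a closed connected manifold $V^N$ with $\mathrm{Ric}>0$, where*
$$N\ge\max(2k+1,6),\qquad\dim X\ge N+\max(k,3).$$
*Then $\partial X$ admits $\mathrm{Ric}>0$.*

*Proof.* Choose a simple homotopy equivalence $K\to X$ from a finite simplicial complex of dimension at most $k$. The induced map $K\to V$ is homotopic to an embedding. Let $W$ be a smooth regular neighbourhood of its image.

Every stable bundle over a $k$-complex has a representative of rank $k$. So there is a bundle $\xi\to W$ of rank $\dim X-N$ such that $TW\oplus\xi$ and $TX$ are stably isomorphic over $K$. Both $X$ and $D(\xi)$ have spines of codimension at least $3$, so their boundary inclusions are isomorphisms on $\pi_1$. The theorem on stable thickenings gives $X\cong D(\xi)$. Apply Lemma 5.1 and Theorem C(2). ∎

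## 6. Attaching handles

In this section $q=\infty$. The tensor $\mathrm{Ric}_f$ does not change when the metric is multiplied by a constant. We first construct the core of a handle, whose shape is suggested by the Bryant soliton. Compare the cap in [Li].

**Lemma 6.1.** *Let $k\ge3$ and $A\in\mathbb R$. The disc $D^k$ admits $(g,f)$ with $\mathrm{Ric}_f>0$ such that, near the boundary,*
$$g=dt^2+g_{S^{k-1}},\qquad f=f(t),\qquad f'>A,\qquad f''>0,$$
*where $t$ increases towards the interior.*

*Proof.* Fix $R>2|A|$. Choose a smooth concave nondecreasing function $\vartheta$ on an interval $[0,z_1]$, with $\vartheta(z)=z$ near $0$ and $\vartheta=R^2$ near $z_1$. The hypersurface
$$\{(x,z)\in\mathbb R^k\times[0,z_1]:\ |x|^2=\vartheta(z)\}$$
is a smooth disc. Its radius $a=\sqrt\vartheta$ satisfies $a''\le0$ and $0\le aa'\le\frac12$. With $w=\sqrt{1+a'^2}$, the meridian and spherical principal curvatures are
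$$\lambda_0=-a''/w^3\ge0,\qquad\lambda_1=1/(aw)>0 .$$
The Ricci eigenvalues are $(k-1)\lambda_0\lambda_1$ and $\lambda_1(\lambda_0+(k-2)\lambda_1)$. Since $k\ge3$, we get $\mathrm{Ric}\ge\lambda_1\mathrm{II}$. Also
$$0\le\nabla^2z=\frac{a'}{w}\,\mathrm{II}\le\tfrac12\lambda_1\mathrm{II}.$$
Take $f=\psi(z)$ with $-1\le\psi'\le-\frac12$ and $\psi''>0$. Then
$$\mathrm{Ric}_f\ge\tfrac12\lambda_1\mathrm{II}+\psi''dz^2 .$$
This is positive definite. Indeed, $\mathrm{II}>0$ at the tip. Elsewhere $\mathrm{II}>0$ in the spherical directions and $dz\neq0$ along the meridian.

Finally, multiply the metric by $R^{-2}$. The end becomes a unit cylinder, on which the inward derivative of $f$ is $-R\psi'\ge R/2>A$. ∎

**Proof of Theorem C(3).** It suffices to attach one handle $D^k\times D^l$, with $k\ge3$ and $l\ge0$, along a given $S^{k-1}\times D^l\subset\Sigma=\partial W$. Let $y$ be the coordinate on $D^l$.

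**Step 1. A collar.** Attach $\Sigma\times[0,6]$ to $W$, continuing the outward normal coordinate $t$. Extend the metric and the weight smoothly to $g_0=dt^2+\gamma_t$ and $f_0$. We arrange that, for $t\ge\frac12$, both $\gamma_t$ and $f_0$ are independent of $t$, and
$$\gamma_t=g_{S^{k-1}}+|dy|^2,\qquad f_0=\tfrac12|y|^2$$
on a neighbourhood of $S^{k-1}\times D^l$. No curvature condition is imposed on the extension. By continuity there is $s\in(0,\frac12)$ such that the slices with $0\le t\le s$ are strictly convex.

Let
$$X=W\cup\big(\Sigma\times[0,1]\big)\cup\big(S^{k-1}\times D^l\times[1,6]\big).$$
Round the re-entrant corner $\{t=1,\ |y|=1\}$ inside $\{1\le t<2\}$, using a monotone curve in the $(|y|,t)$-plane. For $l=0$ there is no such corner. Now $\partial X$ consists of the top face $\{t=6\}$ and a smooth side face $B$. We have $\nu(t)\ge0$ on $B$, and $B$ is weakly convex where $t\ge2$.

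Choose a function $\chi$ with compact support in $\{\frac12<t<4\}$ such that $\nu(\chi)\ge0$ on $B$ and $\nu(\chi)>0$ on $B\cap\{t\le2\}$. A cutoff times the signed distance from $B$ will do. Scale $\chi$ down so that $\phi=t+\chi$ satisfies $\partial_t\phi>0$. Then $\{\frac12\le\phi\le4\}=\{\frac12\le t\le4\}$, and $\phi=t$ on the rest of the collar.

**Step 2. Convexity.** Let $\Phi:[0,6]\to\mathbb R$ be smooth, nondecreasing and zero near $0$, with
$$\Phi'\ge C_1\ \text{on }[s,4],\qquad\Phi'>0\ \text{on }[4,5),\qquad\Phi'=0\ \text{on }[5,6].$$
Use the metric $g=e^{2\Phi(\phi)}g_0$ on the collar, and leave $W$ unchanged. By (2.1), if $C_1$ is large, then $B$ is weakly convex and the level sets of $\phi$ are strictly convex for $0\le\phi<5$.

For $C_2$ large, the form $\nabla^2\phi+C_2\,d\phi^2$ is therefore positive definite on the compact set $\{0\le\phi\le4\}$. On $\{4\le\phi\le6\}$, formula (2.1) shows that it equals
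$$\Phi'\gamma_t+(C_2-\Phi')\,dt^2 .$$
Take also $C_2>\max\Phi'$. Define
$$p=\int_0^{\phi}e^{C_2x-1/x}\,dx\ \text{ on the collar},\qquad p=0\ \text{ on }W.$$
This function is smooth, and for $\phi>0$,
$$\nabla^2p=e^{C_2\phi-1/\phi}\big(\nabla^2\phi+(C_2+\phi^{-2})\,d\phi^2\big).$$
Thus $\nabla^2p\ge0$ on $X$. Its only nonzero null vectors are those based in $W$ and those tangent to slices with $t\ge5$.

**Step 3. The weight.** The tensor $\mathrm{Ric}_{f_0}$ of $g$ is positive on all these null vectors. On $W$ this is the hypothesis. On the slices of $X$ with $t\ge5$, it equals $(k-2)g_{S^{k-1}}+|dy|^2$. By compactness of the unit tangent bundle of $X$, the weight $f=f_0+\Lambda p$ satisfies $\mathrm{Ric}_f>0$ on $X$ for large $\Lambda$.

**Step 4. The cap.** After a constant rescaling, near the top face we have
$$g=dt^2+g_{S^{k-1}}+|dy|^2,\qquad f=\psi_0(t)+\tfrac12|y|^2,\qquad\psi_0''>0 .$$
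Take the disc of Lemma 6.1 with $A=\psi_0'(6)$. Lengthen its cylindrical end, and interpolate between $\psi_0$ and the weight of the disc by a function of $t$ with positive second derivative. This is possible, after adding a constant to the weight of the disc, because the slope there exceeds $\psi_0'(6)$. The inserted cylinder has $\mathrm{Ric}_f>0$.

The weighted product of this longer disc with $(D^l,|dy|^2,\frac12|y|^2)$ has $\mathrm{Ric}_f>0$, and it attaches smoothly to the top face of $X$. The result is diffeomorphic to $W$ with the given handle attached. It has $\mathrm{Ric}_f>0$ and weakly convex boundary. A $C^2$-small conformal change with positive outward derivative makes the boundary strictly convex. ∎

## 7. Proof of Theorem B

Choose a handle decomposition of $M$ ordered by index, and let $H$ be the union of the handles of index at most $2$. By Theorem C(3), it suffices to show that $H$ is $\infty$-positive.

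**Case (1).** Since $M$ is simply connected and $n\ge5$, we may assume that there is one 0-handle and there are no 1-handles [Mi, §8]. Links of circles in $S^{n-1}$ are trivial, so $H$ is a boundary connected sum of $D^{n-2}$-bundles over $S^2$. These bundles are classified by $\pi_1SO(n-2)=\mathbb Z/2$. After handle slides, at most one of them is nontrivial. Thus
$$H\cong H_0\,\natural\,(S^2\times D^{n-2})\,\natural\cdots\natural\,(S^2\times D^{n-2}),$$
where $H_0$ is either $D^n$ or the nontrivial bundle.

The double of $H_0$ is $S^n$ or a linear $S^{n-2}$-bundle over $S^2$. In either case it admits $\mathrm{Ric}>0$, using (4.1) for the bundle. It is obtained from $H_0$ by attaching handles of index at least $n-2\ge3$. So $H_0$ is $2$-positive by Theorem C(1).

Taking a boundary connected sum with $S^2\times D^{n-2}$ amounts to drilling out a standard boundary-parallel $(n-3)$-disc. By Proposition 3.1, $H$ is $2$-positive, and hence $\infty$-positive.

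**Case (2).** Let $V=SU(d)/\pi_1M$, of dimension $N=d^2-1\ge8$. It has $\mathrm{Ric}>0$ and $\pi_2V=0$. The manifold $H$ has the homotopy type of a 2-complex with fundamental group $\pi_1M$, so there is a 2-connected map $H\to V$.

Apply Proposition 5.2 to $X=H\times[0,1]$ with $k=2$. The dimension condition is $n+1\ge N+3$, which is our hypothesis. So the double $\partial X$ of $H$ admits $\mathrm{Ric}>0$. It is obtained from $H$ by attaching handles of index at least $n-2\ge3$. Theorem C(1) shows that $H$ is $\infty$-positive.

**The quotient statement.** Given $\mathrm{Ric}_f>0$ on $M$, choose $j$ so large that $\mathrm{Ric}_f^q>0$ for $q=\dim SU(j)$. Let $g_{SU(j)}$ be a bi-invariant metric. By (4.1), for small $\varepsilon$ the metric
$$g+\varepsilon^2e^{-2f/q}g_{SU(j)}$$
on $M\times SU(j)$ has $\mathrm{Ric}>0$. This is Lott's construction [Lo]. The group $SU(j)$ acts freely and isometrically, with orbit space $(M,g)$. By [GKMS], this orbit space with the quotient measure is an $\mathsf{RCD}^*(K,n+q)$ space for some $K>0$. ∎
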